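\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}

\title{The shape of orders of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large $n$ we prove that the lattice shapes of the orders in number fields of degree $n$, ordered by discriminant, equidistribute with a power saving. This holds for every signature and Galois group, and the cancellation already occurs among the orders of a single discriminant.
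\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a number field of degree $n=m+1$, with ring of integers $\sO_K$ and discriminant $D_K$. The form $\sum_\sigma|\sigma(x)|^2$, summed over the $n$ embeddings of $K$, makes $K\otimes\bR$ a Euclidean space. An order $R$ of index $k$ in $\sO_K$ is a lattice in this space, of covolume $|\Disc R|^{1/2}$, where
\begin{equation}
 \Disc R=k^2D_K.
\end{equation}
All of these lattices contain the vector $1$. The \emph{shape} $\Lambda_R$ is the projection of $R$ to the hyperplane $1^\perp$, dilated to covolume one. Fix for each $K$ an arbitrary isometry of $1^\perp$ with $\bR^m$. Then $\Lambda_R$ is a point of
\begin{equation}
 \sX=\SL_m(\zed)\backslash\SL_m(\bR),
\end{equation}
which carries an invariant probability measure. The basic question is whether the lattices which arise in this way, listed by discriminant, look like random lattices.

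Terr \cite{T97} showed that they do when $n=3$. Bhargava and Harron \cite{BH16} treated $S_n$-fields of degree $n=3,4,5$, first for orders (counted with their resolvents) and then, by a sieve, for maximal orders. They conjectured that the result for maximal orders holds in all degrees. For cubic fields Hough \cite{H19} obtained a power saving in the cuspidal Weyl sums on $\sX$, and Hough and Lee \cite{HL24} treated the Eisenstein spectrum. Further refinements are due to Yifrach \cite{Y22} and Vemulapalli \cite{V24}. All of this work depends on the parametrization of rings of rank at most $5$ by prehomogeneous vector spaces.

We answer the question for orders in all large degrees. Put
\begin{equation}\label{exponents}
 \alpha=\max_{0\le d<m}\frac{d(m-d)+1}{m+d},\qquad \gamma=\gamma_m=\max_{0\le d<m}\frac{d(m-d)}{m+d},
\end{equation}
with $d$ an integer. Then $\gamma<\alpha$, and both are $(3-2\sqrt2)m+O(1/m)$. For a function $\phi$ on $\sX$ let
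\begin{equation}
 \|\phi\|=\sup_x|\phi(x)|+\sup_{x\in\sX,\ 1\ne h\in\SL_m(\bR)}\frac{|\phi(xh)-\phi(x)|}{\|h-1\|}.
\end{equation}
This is finite for cusp forms and for smooth functions of compact support. Define the Weyl sum of a single field and index,
\begin{equation}
 W_K(k,\phi)=\sum_{[\sO_K:R]=k}\left(\phi(\Lambda_R)-\int_\sX\phi\right).
\end{equation}
Sums over $K$ run over one field of degree $n$ from each isomorphism class.

\begin{theorem}\label{main_theorem}
There is an absolute constant $n_0$, and for each $n\ge n_0$ a number $\delta>0$, such that the following holds. For any non-empty set $\Sigma$ of number fields of degree $n$ there is $c_\Sigma>0$ with
\begin{equation}\label{main_asymptotic}
 \sum_{K\in\Sigma}\ \sum_{\substack{R\subset \sO_K\\|\Disc R|\le X}}\phi(\Lambda_R)=c_\Sigma X^{\frac\alpha2}\int_\sX\phi+O_n\left(\|\phi\|X^{\frac\alpha2-\delta}\right).
\end{equation}
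Moreover,
\begin{equation}\label{absolute_sum}
 \sum_{K,k:\ k^2|D_K|\le X}|W_K(k,\phi)|\ll_n\|\phi\|X^{\frac\alpha2-\delta}.
\end{equation}
If $\phi$ is a cusp form and an eigenfunction of the Hecke operators, the left side of \eqref{absolute_sum} is $O_{\phi,\epsilon}(X^{\frac\gamma2+\epsilon})$.
\end{theorem}

Taking for $\Sigma$ the $S_n$-fields of a given signature proves the analogue for orders of the Bhargava--Harron conjecture when $n\ge n_0$. These fields have no automorphisms, so the sum is then over isomorphism classes of orders. Any other Galois group is allowed as well, although maximal orders need not equidistribute for other groups, as \cite{BH16} observes for $D_4$.

The absolute values in \eqref{absolute_sum} mean that a typical order belongs to an equidistributed set of orders having the same field and the same discriminant. This is false for cubic orders, a positive proportion of which are maximal. There is also a result in which the discriminant is not averaged at all.

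\begin{theorem}\label{single_theorem}
Let $n\ge n_0$. There is $\delta>0$ such that, for every integer $D\neq0$,
\begin{equation}\label{single_bound}
 \sum_{K,k:\ k^2D_K=D}|W_K(k,\phi)|\ll_n\|\phi\|\,|D|^{\frac\gamma2-\delta}.
\end{equation}
If $K$ has degree $n$ and every prime factor of $k$ has multiplicity at least $24m^5$, then the average of $\phi(\Lambda_R)$ over the orders of index exactly $k$ in $\sO_K$ is
\begin{equation}
 \int_\sX\phi+O_K\left(\|\phi\|k^{-\delta}\right).
\end{equation}
\end{theorem}

Some hypothesis on $k$ is needed, since a field has only boundedly many orders of each prime index.

The conjecture of \cite{BH16} for maximal orders remains open. In the degrees considered here the maximal orders have density zero among all orders, and our theorems say nothing about them. The constant $n_0$ is effective but very large.

The exponents \eqref{exponents} were found by Isham \cite{I22}, building on Brakenhoff \cite{B09}, as lower bounds for the global and local growth of the number of subrings of $\zed^n$ and of $\sO_K$. Kaplan, Marcinek and Takloo-Bighash \cite{KMT15} obtained asymptotics for $n\le5$ and the upper bound $\frac n2-\frac76$ for the exponent when $n>5$. See \cite{CIK25} and \cite{BPS26} for more recent work. The case $\phi=1$, $\Sigma=\{K\}$ of \eqref{main_asymptotic} shows that Isham's lower bound is sharp in large degree.

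\subsection{Discussion of method}
Brakenhoff observed that every lattice between $\zed+a^2\sO_K$ and $\zed+a\sO_K$ is a ring. More generally, the orders $R$ with a given quotient $\sO_K/R$ are permuted by a congruence subgroup of $\SL_m(\zed)$, whose level $q$ measures how far $R$ is from having this form. Using the bounds of Clozel, Oh and Ullmo \cite{COU01}, we show that any set of sublattices with such an invariance equidistributes, provided that its size is large compared to $q$ and $D_K$.

The main work is to show that the number of orders decays like a large power of $q|D_K|$. This is Theorem \ref{local_theorem}. The power is proportional to $n$, so the bound of Lemke Oliver and Thorne \cite{LT22} suffices to sum over fields, and no asymptotic count of fields is needed.

The local estimate is proved first for subrings of $\zed_p^n$ with $p$ large. We show that such a ring is essentially trapped between two lattices determined by a few of its elements. This step is modeled on the enumeration of $p$-groups by Sims \cite{S65} and of commutative algebras by Poonen \cite{P08}, and uses a minimization in the style of Petridis \cite{P12}. It gives the exponent up to $o(n)$. The error is then removed by an induction on $n$ in which one coordinate is deleted at a time. Finally we pass to all primes and all \'etale algebras by resolution of singularities, as in the work of Denef \cite{D87} and of du Sautoy and Grunewald \cite{dSG00}, with an additional argument to obtain uniformity in the ramification.

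\subsection*{Notation and conventions}
On $\overline{\bQ}_p$ we normalize $v(p)=1$ and $|x|=p^{-v(x)}$. The length of a finite $\zed_p$-module $N$ is $\ell(N)$, and $N[y]$ is the kernel of $y$ on $N$. For submodules $A,B$ of a common module, write
\[
 \ell(A\mid B)=\ell\big(A/(A\cap B)\big)=\ell\big((A+B)/B\big).
\]
This satisfies the triangle inequality. Vectors are multiplied coordinatewise. Subrings contain $1$, and those which we count have finite index. The norm of a real matrix is its operator norm, and $x_+=\max(x,0)$. We use the constants
\[
 \omega=\sqrt2-1,\qquad\beta=1-\omega=0.5857\ldots,\qquad\kappa=\omega^2=0.1715\ldots,
\]
which satisfy $\kappa(2+\sqrt2)=\beta$ and
\begin{equation}\label{square_identity}
 y(x-y)=\kappa x(x+y)-(y-\omega x)^2.
\end{equation}
In particular $\kappa m-\frac1{4m}\le\gamma_m\le\kappa m$.

\section{Orders and lattices}
A \emph{type} is a vector $\lambda$ with $0\le\lambda_1\le\dots\le\lambda_m$. Its entries are integers, except in Section \ref{ramified_section}. Set
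\begin{equation}
 |\lambda|=\sum_i\lambda_i,\qquad\rho(\lambda)=\sum_{i<j}(\lambda_j-\lambda_i),\qquad u(\lambda)=(\lambda_m-2\lambda_1)_+.
\end{equation}
We call $\lambda$ \emph{free} if $u(\lambda)=0$. With $\lambda_l^*=\#\{i:\lambda_i\ge l\}$ one has $\rho(\lambda)=\sum_{l\ge1}\lambda_l^*(m-\lambda_l^*)$.

The group $\bigoplus\zed/p^{\lambda_i}\zed$ is said to have type $\lambda$. The type of a sublattice or subring is that of the quotient by it. By Birkhoff's formula \cite{B35}, if $\nu_i\le\mu_i$ for all $i$, a group of type $\mu$ has between $1$ and $O_m(1)$ times
\begin{equation}\label{birkhoff}
 p^{\sum_l\nu_l^*(\mu_l^*-\nu_l^*)}
\end{equation}
subgroups with quotient of type $\nu$. In particular $\zed_p^m$ has between $p^{\rho(\lambda)}$ and $O_m(p^{\rho(\lambda)})$ sublattices of type $\lambda$.

Let $\sO$ be a commutative ring which is free of rank $n$ over $\zed_p$. Identify the lattices between $\zed_p$ and $\sO$ with the sublattices of $\sO/\zed_p\cong\zed_p^m$.

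\begin{lemma}\label{ring_lemma}
The set of subrings of $\sO$ of type $\lambda$ is stable under the elements of $\GL_m(\zed_p)$ congruent to $1$ modulo $p^{u(\lambda)}$. The proportion of lattices of type $\lambda$ which are rings depends only on $\sO$ and the numbers $(\lambda_l-\lambda_i-\lambda_j)_+$. It is $1$ if $\lambda$ is free.
\end{lemma}
\begin{proof}
Let $1,x_1,\dots,x_m$ be a basis of $\sO$, with $x_ix_j\equiv\sum_lz_{ij}^lx_l$ modulo $\zed_p$. The span of $1$ and the $p^{\lambda_i}x_i$ is a ring if and only if
\[
 v(z_{ij}^l)\ge(\lambda_l-\lambda_i-\lambda_j)_+\qquad\text{for all }i,j,l.
\]
This depends only on the basis modulo $p^{u(\lambda)}$. A Haar random basis gives a uniformly random lattice of type $\lambda$.
\end{proof}

\begin{lemma}\label{free_lemma}
If $\lambda$ is free then $\rho(\lambda)\le\gamma|\lambda|$. For each $e\ge m$ there is a free $\lambda$ with $|\lambda|=e$ and $\rho(\lambda)\ge\gamma(e-3m)$. The maximum defining $\alpha$ is attained at only one $d$, and $\alpha>\gamma+\frac1{2m}$.
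\end{lemma}
\begin{proof}
If $\lambda$ is free and $a=\lambda_1$, then
\[
 \rho(\lambda)=\sum_{a<l\le2a}\lambda_l^*(m-\lambda_l^*)\le\gamma\sum_{a<l\le 2a}(m+\lambda_l^*)=\gamma|\lambda|.
\]
Let $d_1$ attain the maximum defining $\gamma$. Then $\alpha\ge\gamma+\frac1{m+d_1}>\gamma+\frac1{2m}$. Write $e=a(m+d_1)+r$ with $m\le r<3m$. Add the type with $m-d_1$ entries $a$ and $d_1$ entries $2a$ to the type of size $r$ whose entries differ by at most $1$. The sum is free and has $\rho\ge\gamma(e-r)$.

With $N=m+d$, the quantity maximized in $\alpha$ is $3m-N-(2m^2-1)/N$, which is strictly concave. Two maximizers would be consecutive and would give $N(N+1)=2m^2-1$. This is impossible by parity.
\end{proof}

The only information which we need about the fields is the following.

\begin{theorem}[\cite{LT22}, Theorem 1.1]\label{field_theorem}
For $n\ge6$ there are $O_n(X^{1.564(\log n)^2})$ number fields of degree $n$ with $|D_K|\le X$.
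\end{theorem}

\section{Background regarding Hecke operators}
Let $m\ge3$, $\Gamma=\SL_m(\zed)$, and let $\Gamma(q)$ be the principal congruence subgroup of level $q$. The point $\Gamma g\in\sX$ is the lattice $\zed^mg$. We extend functions on $\sX$ to all lattices by making them invariant under dilation.

Let $b\in\GL_m(\bQ)$ have positive determinant and elementary divisors $b_1,\dots,b_m$, with each $b_{i+1}/b_i$ a positive integer. The Hecke operator $T_b$ sends $\phi$ to the average of $\phi(\zed^mb'g)$ over $b'\in\Gamma\backslash\Gamma b\Gamma$.

\begin{theorem}[\cite{COU01}, Section 1]\label{hecke_theorem}
On the functions of mean zero in $L^2(\sX)$,
\[
 \|T_b\|\ll_{m,\epsilon}\prod_{i\le m/2}\left(\frac{b_{m+1-i}}{b_i}\right)^{-\frac12+\epsilon}.
\]
\end{theorem}

We use this with the exponent $-\frac13$. It implies equidistribution for sets of lattices which are much less symmetric than a Hecke orbit.

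\begin{lemma}\label{mixing_lemma}
Put $\delta_0=\frac1{4m^4}$. Let $S$ be a set of sublattices of $\zed^m$, all of the same index, which is stable under $\Gamma(q)$. If $\phi$ has mean zero then, for every $g\in\SL_m(\bR)$,
\[
 \sum_{L\in S}\phi(Lg)\ll_m\|\phi\|\,q\,\|g\|\,\|g^{-1}\|\,|S|^{1-\delta_0}.
\]
\end{lemma}
\begin{proof}
Assume that $\|\phi\|=1$ and $S\neq\emptyset$. Set $F(g)=|S|^{-1}\sum_L\phi(Lg)$. This is a function on $\Gamma(q)\backslash\SL_m(\bR)$, a space which we give its probability measure.

Let $L=\zed^m\xi$ and $L'=\zed^m\xi'$ lie in $S$, with $\det\xi=\det\xi'>0$, and put $b=\xi'\xi^{-1}\in\SL_m(\bQ)$. After passing to a finite cover and translating $g$ by $\xi$, the mean of $\phi(Lg)\overline{\phi(L'g)}$ becomes $\langle\phi,T_b\phi\rangle$. This is $O(H^{-1/3})$, where $H=b_m/b_1$. Also $HL'$ is a sublattice of $L$ of index $H^m$. Hence for each $L$ there are $O(T^{m^2})$ lattices $L'$ with $H\le T$. Choosing $T=|S|^{3/(3m^2+1)}$ gives
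\[
 \|F\|_2^2\ll T^{m^2}|S|^{-1}+T^{-1/3}\ll|S|^{-1/(3m^2+1)}.
\]

Now fix $g$ and let $r=|F(g)|\le1$. We have $|F(gh)|\ge r/2$ on the set $\|h-1\|\le r/2$, which has volume $\gg r^{m^2-1}$. An element of $\Gamma$ carrying one such point $gh$ to another has norm $O(\|g\|\|g^{-1}\|)$. Also $[\Gamma:\Gamma(q)]\le q^{m^2}$. Therefore
\[
 r^{m^2+1}\ll\left(q\|g\|\|g^{-1}\|\right)^{m^2}\|F\|_2^2.
\]
The lemma follows, since $(m^2+1)(3m^2+1)\le4m^4$.
\end{proof}

\section{Estimates regarding subrings of $\zed_p^n$}
Let $N_p(\lambda)$ be the number of subrings of $\zed_p^n$ of type $\lambda$, and define
\begin{equation}
 \dim\lambda=\limsup_{p\to\infty}\log_pN_p(\lambda).
\end{equation}
Write $\sigma_0,\dots,\sigma_m$ for the coordinates on $\zed_p^n$, and put $M=\zed_p^m$. The map $R\mapsto I=R\cap\ker\sigma_0$ is a type preserving bijection from subrings of $\zed_p^n$ to lattices in $M$ which are closed under multiplication. We call these lattices \emph{multiplicative}. Diagonal lattices are multiplicative, so $0\le\dim\lambda\le\rho(\lambda)$.

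\begin{theorem}\label{split_theorem}
There are absolute constants $0<\theta<\frac12$ and $m_0$ such that, for $m\ge m_0$ and all $\lambda$,
\begin{equation}\label{def_E}
 \sE(\lambda):=(1-\theta)\dim\lambda+\theta\rho(\lambda)+\theta m\,u(\lambda)\le\gamma|\lambda|.
\end{equation}
\end{theorem}

The term in $u$ will control the level in Lemma \ref{mixing_lemma}, and the term in $\rho$ will control ramification.

In this section $\epsilon$ is a small absolute constant, $\theta=\epsilon/4$, and $m\ge61\epsilon^{-4}$. Implied constants are absolute and do not depend on $\epsilon$. For a non-zero type $\lambda$ write
\[
 e=|\lambda|,\qquad c=\lambda_m.
\]
The prime $p$ is taken large in terms of $\epsilon$ and $\lambda$, so that a number of choices which is bounded independently of $p$ is at most $p^{\epsilon^3e}$.

For lattices, $A\lesssim B$ means $\ell(A\mid B)=O(\epsilon e)$, and $A\approx B$ means $A\lesssim B\lesssim A$. Suppose that $B\subset A$, $B'\subset A'$, $A\approx A'$ and $B\approx B'$. Then the types of $A/B$ and $A'/B'$ differ by $O(\epsilon e)$ in the norm $\|\cdot\|_1$, because both groups are subquotients of $(A+A')/(B\cap B')$.

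\subsection{Approximate structure}
For $G\subset M$ let $\Phi(G)$ be the lattice spanned by $p^{2c}M$ and the products $gg'$ with $g,g'\in G$.

\begin{lemma}\label{covering_lemma}
Suppose $mc\le30e$, and let $I\subset M$ have type $\lambda$. There are a set $G\subset I$ with $|G|\le2\epsilon m$ and an element $x\in M$ with $xM\supset p^cM$, such that
\[
 I\lesssim xM,\qquad xI\lesssim\Phi(G),\qquad\Phi(G)\lesssim x^2M.
\]
\end{lemma}
\begin{proof}
In this proof $\fa,\fb$ denote ideals of $M$ containing $p^cM$. There are $(c+1)^m$ of these. Choose $\fa$ to minimize $\ell(I\mid\fa)-\epsilon\ell(M/\fa)$, and put $H=I\cap\fa$. Comparing $\fa$ with $M$ and with $\fb\subset\fa$ gives
\[
 \ell(I/H)\le30\epsilon e,\qquad\ell(H\mid\fb)\ge\epsilon\ell(\fa/\fb).
\]

Let $V$ be spanned by $r=\lceil\epsilon m\rceil$ random elements of $H$. The group $H/(H\cap\fb)$ is a sum of $m$ cyclic groups. With probability $1-O(1/p)$, $V$ surjects onto the sum of the $r$ largest of them. As $p$ is large, we may fix $V$ so that
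\begin{equation}\label{V_spread}
 \ell(V\mid\fb)\ge\epsilon^2\ell(\fa/\fb)\qquad\text{for all }\fb\subset\fa.
\end{equation}

Let $G$ consist initially of the generators of $V$. As long as some $y\in H$ has $\ell(yV\mid\Phi(G))>\epsilon^3e$, add $y$ to $G$. Since $\ell(M/p^{2c}M)\le60e$, there are at most $60\epsilon^{-3}$ steps. At the end $|G|\le2\epsilon m$. Write $\Phi=\Phi(G)$.

Take $x\in V$ and $y\in H$ independently from Haar measure, and let $\fb(x)=xM+p^cM$. Conditioning on $y$, the probability that $xy\in\Phi$ is at least $p^{-\epsilon^3e}$. Conditioning on $x$ and using \eqref{V_spread}, it is at most
\[
 (c+1)^m\max_{x\in V}p^{-\epsilon^2\ell(\fa/\fb(x))-\ell(xH\mid\Phi)}.
\]
So some $x\in V$, with $\fb=\fb(x)$, has $\ell(\fa/\fb)\le2\epsilon e$ and $\ell(xH\mid\Phi)\le2\epsilon^3e$.

Replace each coordinate of $x$ of valuation greater than $c$ by $p^c$, so that $xM=\fb$. If $z$ is the change made to $x$, then $\ell(z\fa\mid p^{2c}M)\le\ell(\fa/\fb)$. Thus $xH\lesssim\Phi$ still holds. The three claims follow from $I\approx H\subset\fa\approx\fb$ and $\Phi\subset\fa^2\approx\fb^2$.
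\end{proof}

Let $\lambda^{(a)}$ be the type with $\lfloor\omega m\rfloor$ entries equal to $2a$ and the others equal to $a$.

\begin{lemma}\label{structure_lemma}
Suppose $mc\le30e$. For all but at most $p^{(\kappa-\epsilon)me}$ of the multiplicative lattices $I$ of type $\lambda$, there are an integer $0\le a\le2c$ and a set $G\subset I$ with
\begin{equation}\label{structured}
 |G|\le2\epsilon m,\qquad\Phi(G)\approx p^{2a}M,\qquad\|\lambda-\lambda^{(a)}\|_1=O(\sqrt\epsilon\,e).
\end{equation}
\end{lemma}
\begin{proof}
Take $G$ and $x$ from Lemma \ref{covering_lemma}. As $I$ is multiplicative, $\Phi=\Phi(G)\subset I$. Define
\[
 \Psi=xM\cap x^{-1}\Phi,\qquad J=I\cap\Psi,\qquad\Omega=\Phi\cap\Psi.
\]
Then $\Omega\subset J\subset\Psi$ and $J\approx I$. Also $\Omega\approx\Phi\approx\Phi\cap x^2M=x\Psi$.

Let $\mu$ and $\nu$ be the types of $\Psi/\Omega$ and $\Psi/J$. Their entries are at most $2c$. Put $\Delta=\ell(xM/\Psi)$. Since $|\mu|=\ell(M/xM)+O(\epsilon e)$,
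\begin{equation}\label{length_sum}
 e=\Delta+|\mu|+|\nu|+O(\epsilon e).
\end{equation}

The pair $(\Omega,\Psi)$ is determined by $G$ and $x$ modulo $p^{2c}$, so there are $p^{O(\epsilon me)}$ possibilities for it. Given $J$, there are $p^{O(\epsilon me)}$ possibilities for $I$. By \eqref{birkhoff}, \eqref{square_identity} and \eqref{length_sum}, the logarithm to base $p$ of the number of $I$ with given $(\Delta,\mu,\nu)$ is at most
\[
 \kappa me-\kappa m\Delta-\kappa\rho(\mu)-\sum_l(\nu_l^*-\omega\mu_l^*)^2+O(\epsilon me).
\]
After discarding at most $p^{(\kappa-\epsilon)me}$ lattices we may therefore assume that
\begin{equation}\label{stability}
 \Delta=O(\epsilon e),\qquad\rho(\mu)=O(\epsilon me),\qquad\sum_l(\nu_l^*-\omega\mu_l^*)^2=O(\epsilon me).
\end{equation}

The first bound gives $\Psi\approx xM$ and $\Omega\approx x^2M$. So $\mu$ is within $O(\epsilon e)$ of the sorted vector of valuations of the coordinates of $x$. By the second bound, some entry $a$ of $\mu$ satisfies $\sum_i|\mu_i-a|\le2\rho(\mu)/m=O(\epsilon e)$. Hence $\Psi\approx p^aM$ and $\Phi\approx p^{2a}M$. Comparing $I$ and $J$ with $I\cap p^aM$ shows that $\sum_i|\lambda_i-a-\nu_i|=O(\epsilon e)$.

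The last sum in \eqref{stability} has at most $2c$ non-zero terms, so $\sum_l|\nu_l^*-\omega\mu_l^*|=O(\sqrt\epsilon\,e)$ by Cauchy--Schwarz. Conjugation of types preserves the distance $\|\cdot\|_1$, and $a\le2c\le\epsilon e$. Thus $\nu$ is within $O(\sqrt\epsilon\,e)$ of the type with $\lfloor\omega m\rfloor$ entries $a$ and the others $0$.
\end{proof}

\subsection{Deleting a coordinate}
Let $R\subset\zed_p^n$ be a subring of type $\lambda$, and choose $0\le j\le m$. Let $R'\subset M'=\zed_p^m$ be the ring obtained by forgetting coordinate $j$. Its type $\lambda'$ has $m-1$ entries. Let $p^b$ be the order of the $j$th standard basis vector in $\zed_p^n/R$. Then $b\le c$, with equality for some $j$. The group $M'/R'$ is the quotient of $\zed_p^n/R$ by a cyclic group of order $p^b$. So $\lambda_l^*-\lambda_l'^*\in\{0,1\}$, and
\begin{equation}\label{interlace}
 |\lambda'|=e-b,\qquad\|\lambda-(0,\lambda')\|_1=b,\qquad\rho(\lambda)\le\rho(\lambda')+mc.
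\end{equation}
The ring $R$ is recovered from $j$, $R'$ and the homomorphism $\varphi:R'\to\zed/p^b\zed$ induced by $\sigma_j$.

For $i\ne j$ define $t_i$ by $(\sigma_i-\sigma_j)(R)=p^{t_i}\zed_p$, and put $t=\max t_i$. Then $t\le b$. The lattice $R\cap\ker\sigma_j\subset M'$ has type $\lambda$, and its $i$th projection is $p^{t_i}\zed_p$. Hence
\begin{equation}\label{contacts}
 \sum_it_i\le e,\qquad\min_it_i=\lambda_1.
\end{equation}

\begin{lemma}\label{fiber_lemma}
Fix $j$, $R'$, $b$ and the $t_i$. If $t=b$ there is at most one corresponding $R$. Suppose $t<b$. Let $G'\subset R'$ be finite, and let $R''$ be the $\zed_p$-algebra generated by $G'$ and $p^{2c}M'$. Then the number of corresponding $R$ is at most
\[
 m^2p^{(|G'|+1)c}\max_y\left|R'/(R''+yR'+p^{b-t}R')\right|,
\]
where $y$ runs over the elements of $R'$ with $v(y_i)=t_i$ for all $i$.
\end{lemma}
\begin{proof}
If $t_i=b$ then $\varphi=\sigma_i\bmod p^b$. Suppose $t<b$. Fix a basis $r_0,\dots,r_{m-1}$ of $R'$, and consider $x=\sum_lz^lr_l$ for $z=1,\dots,m^2$. For each $\varphi$ and $i$, the residue of $p^{-t_i}(\sigma_i-\varphi)(x)$ modulo $p$ is a non-zero polynomial in $z$ of degree less than $m$. Some $z$ is a root of none of these $m$ polynomials.

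Subtract from this $x$ the least non-negative residue of $\varphi(x)$. We obtain $y\in\ker\varphi$ with $v(y_i)=t_i$, and $y$ belongs to a list of at most $m^2p^c$ elements which does not depend on $\varphi$.

Fix $y$ and the values of $\varphi$ on $G'$. Every $\varphi$ vanishes on $p^{2c}M'\subset p^cR'$, so $\varphi$ is now determined on $R''+yR'$. It is also determined on $p^{b-t}R'$, since $\varphi\equiv\sigma_i\bmod p^t$ when $t_i=t$. The difference of two such maps is thus a homomorphism from the displayed quotient to a cyclic group.
\end{proof}

\begin{lemma}\label{deletion_lemma}
Suppose that $mc\le30e$, $\lambda_m\ge3\lambda_1$ and $\dim\lambda>(\kappa-\epsilon)me$. Then there are $b\le c$ and $\lambda'$ satisfying \eqref{interlace} such that
\[
 \dim\lambda\le\dim\lambda'+\kappa(mb+e)-\frac e{200}.
\]
\end{lemma}
\begin{proof}
By the last hypothesis, the exceptions in Lemma \ref{structure_lemma} may be ignored in computing $\dim\lambda$. So consider the rings $R$ for which \eqref{structured} holds. For these $e=\sqrt2\,ma+O(\sqrt\epsilon\,e)$, and hence, for any $b$,
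\begin{equation}\label{threshold}
 \kappa(mb+e)=\beta ma+\kappa m(b-2a)+O(\sqrt\epsilon\,e).
\end{equation}

We choose the coordinate $j$ as follows. If $c\ge2.1a$, take $j$ with $b=c$. Otherwise $\lambda_1<0.7a$. In that case declare two coordinates equivalent if they agree on $R$ modulo $p^{\lambda_1+1}$. By \eqref{contacts} there are at least two classes. Take $j$ in a smallest class, so that $t_i>\lambda_1$ for at most $m/2$ indices $i$.

Fix $a,j,b,\lambda'$ and the $t_i$. For each $R'$ which occurs, select one ring above it with these data, and let $G'\subset R'$ be the image of its set $G$. We apply Lemma \ref{fiber_lemma} with this $G'$, noting that $(|G'|+1)c=O(\epsilon e)$. The algebra $R''$ contains $p^{2c}M'$ and the image of $\Phi(G)$. Coordinate $0$ accounts for length at most $2c$, so $p^{2a}M'\lesssim R''$.

Let $N$ be the image of $R'$ in $M'/p^{2a}M'$. It follows that at most $p^{h+O(\sqrt\epsilon e)}$ rings lie above $R'$, whenever $h\ge0$ is such that
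\[
 \min\left(\ell(N/yN),\ \ell(N/p^{b-t}N)\right)\le h+O(\sqrt\epsilon\,e)
\]
for all $y$ as in Lemma \ref{fiber_lemma}.

By \eqref{structured} and \eqref{interlace}, for all $r\ge0$,
\[
 \ell(N/p^rN)=\ell(N[p^r])=\beta m\min(r,a)+O(\sqrt\epsilon\,e).
\]
Also $\ell(N/yN)=\ell(N[y])$, and $N[y]\subset N[p^t]$ because $y$ divides $p^t$ in $M'$. Since $\min(t,b-t)\le b/2$, we may take
\begin{equation}\label{first_h}
 h=\beta m\min(a,b/2).
\end{equation}

When $c<2.1a$ there is a second bound. Let $N_1=N[y]\cap(p^aM'/p^{2a}M')$. Then $\ell(N[y]/N_1)\le\ell(R'\mid p^aM')=O(\sqrt\epsilon\,e)$. The group $p^{\lambda_1}N_1$ lies in $p^{a+\lambda_1}M'/p^{2a}M'$, and is supported on the coordinates with $t_i>\lambda_1$. So its length is at most $\frac m2(a-\lambda_1)$. Adding $\ell(N[p^{\lambda_1}])$, we may take
\begin{equation}\label{second_h}
 h=\beta m\lambda_1+\frac m2(a-\lambda_1)\le\beta ma-0.3\left(\beta-\tfrac12\right)ma.
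\end{equation}

We use \eqref{first_h} unless $1.9a<b<2.1a$. In that case $c<2.1a$ by the choice of $j$, and we use \eqref{second_h}. This gives
\[
 \frac{\beta ma+\kappa m(b-2a)-h}{ma}\ge
 \begin{cases}
 0.1\kappa,& b\ge2.1a,\\
 0.1(\beta/2-\kappa),& b\le1.9a,\\
 0.3(\beta-\frac12)-0.1\kappa,&1.9a<b<2.1a.
 \end{cases}
\]
Each of these numbers exceeds $0.0085$, and $0.0085/\sqrt2>1/200$. For $\epsilon$ small the lemma follows from \eqref{threshold}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split_theorem}]
Let $s_m$ be the supremum of $\sE(\lambda)/|\lambda|$ over non-zero types with $m$ entries. For free types $\sE(\lambda)=\rho(\lambda)$, so $\gamma_m\le s_m\le2m$. We claim that, for $m\ge61\epsilon^{-4}$,
\begin{equation}\label{recursion}
 s_m\le s:=\max\left(\gamma_m,\ s_{m-1}+\kappa-\frac1{400}\right).
\end{equation}
Since $\gamma_m-\gamma_{m-1}\ge\kappa-\frac1{4m}$, this implies $s_m-\gamma_m\le(s_{m-1}-\gamma_{m-1}-\frac1{800})_+$. Thus $s_m=\gamma_m$ for all large $m$, as required.

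Suppose that \eqref{recursion} fails. Among the types with $\sE(\lambda)>s|\lambda|$ choose one with $e=|\lambda|$ least. By Lemma \ref{free_lemma}, $u=u(\lambda)>0$.

We first show that $\lambda_m\ge3\lambda_1$. If not, $\tau=\lambda_1-u$ is positive. Define
\[
 \psi_i=\min\big(\max(\lambda_i-2u,\tau),2\tau\big),\qquad\tilde\lambda=\lambda-\psi.
\]
Then $\psi$ is a non-zero free type, and $\tilde\lambda$ is a type with $\tilde\lambda_1=u$ and $\tilde\lambda_m=3u$. If either $\lambda_l>\lambda_i+\lambda_j$ or $\tilde\lambda_l>\tilde\lambda_i+\tilde\lambda_j$, then $\lambda_i,\lambda_j<\lambda_1+u$ and $\lambda_l>2\lambda_1$, so that $\psi_l=\psi_i+\psi_j$. By Lemma \ref{ring_lemma}, the proportion of rings is the same for $\lambda$ and $\tilde\lambda$. Hence
\[
 \sE(\tilde\lambda)=\sE(\lambda)-\rho(\psi)>s|\lambda|-\gamma_m|\psi|\ge s|\tilde\lambda|,
\]
contrary to minimality.

Note that $s_{m-1}\ge\kappa m-1$. Suppose that $mc>30e$. From each ring of type $\lambda$ delete a coordinate with $b=c$. By \eqref{contacts}, $\ell(R'/yR')=\sum t_i\le e$. Lemma \ref{fiber_lemma} with $G'=\emptyset$ then gives $\dim\lambda\le\dim\lambda'+2e$ for some $\lambda'$ as in \eqref{interlace}. So
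\[
 \sE(\lambda)\le s_{m-1}(e-c)+2e+2\theta mc\le s_{m-1}e+2e-\frac{mc}{10}\le se,
\]
a contradiction.

Suppose finally that $mc\le30e$. We have $\dim\lambda\ge\sE(\lambda)-2\theta me>(\kappa-\epsilon)me$, so Lemma \ref{deletion_lemma} applies. It gives
\begin{align*}
 \sE(\lambda)&\le s_{m-1}(e-b)+\kappa(mb+e)-\frac e{200}+2\theta mc\\
 &\le\left(s_{m-1}+\kappa-\frac1{200}+\frac{30}m+60\theta\right)e\le se,
\end{align*}
again a contradiction.
\end{proof}

\section{Treatment of the remaining primes}\label{ramified_section}
From now on $m\ge m_0$, and implied constants may depend on $n$. Let $A$ be an \'etale algebra of degree $n$ over $\bQ_p$, with maximal order $\sO$, and let $\fd=v(\Disc\sO)$. Note that $\fd=O(1)$. Write $N_A(\mu)$ for the number of subrings of $\sO$ of type $\mu$.

\begin{theorem}\label{local_theorem}
There is an absolute constant $\eta>0$ such that, uniformly in $p$, $A$ and $\mu$,
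\[
 N_A(\mu)\ll(1+|\mu|)^{m^2}p^{\gamma(|\mu|+\fd/2)-\eta m(u(\mu)+\fd)}.
\]
\end{theorem}

Let $\sigma_0,\dots,\sigma_m$ be the homomorphisms $A\to\overline\bQ_p$. To a basis $r_1,\dots,r_m$ of $R/\zed_p$, where $R\subset\sO$ is a subring, attach the matrix
\begin{equation}\label{def_g}
 g=(\sigma_jr_i-\sigma_0r_i)_{1\le i,j\le m}.
\end{equation}
Its rows span the kernel of $\sigma_0$ on $R\otimes\overline\zed_p$, which is closed under multiplication. Also $(\det g)^2=\Disc R$. The \emph{geometric type} $\lambda$ of $R$ is the vector of valuations of the elementary divisors of $g$. Its entries are rational, with bounded denominator. Since $g$ is the product of a matrix of type $\mu$ and the matrix attached to $\sO$,
\begin{equation}\label{compare_types}
 \lambda_i\ge\mu_i,\qquad|\lambda|=|\mu|+\fd/2.
\end{equation}
Let $N_A'(\lambda)$ count the subrings of geometric type $\lambda$. We bound this in two ways. Theorem \ref{split_theorem} states that $\dim\lambda\le B(\lambda)$ for integral $\lambda$, where
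\[
 B(\lambda)=\frac{\gamma|\lambda|-\theta\rho(\lambda)-\theta m\,u(\lambda)}{1-\theta}.
\]
The function $B$ is Lipschitz and homogeneous of degree one.

\begin{lemma}\label{transfer_lemma}
Uniformly in $p$, $A$ and $\lambda$, we have $N_A'(\lambda)\ll(1+|\lambda|)^{m^2}p^{B(\lambda)}$.
\end{lemma}
\begin{proof}
Let $g$ be an $m\times m$ matrix of variables, with rows $g_i$, and put $dg=\bigwedge dg_{ij}$. Let $P$ run over the non-zero entries of the vectors $(g_ig_j)\operatorname{adj}(g)$. The row span of a non-singular integral matrix is closed under multiplication exactly when $v(P(g))\ge v(\det g)$ for all $P$. Let $\sF$ consist of the $P$ and all the minors of $g$.

By Hironaka's theorem there is a proper map $h:Y\to\mathbb A^{m^2}$, with $Y$ smooth, which is an isomorphism above the set where no $f\in\sF$ vanishes, and such that the preimage of the complement is a divisor $\bigcup Y_i$ with simple normal crossings. We work over a number field $L$ over which all the geometric components of the $Y_i$ and of their intersections are defined.

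Cover $Y$ by finitely many affine charts with the following properties. Each has \'etale coordinates $y_1,\dots,y_{m^2}$. The divisors which meet the chart have a common point and are cut out by some of these coordinates; we write $y_i$ for the equation of $Y_i$. Each $f\circ h$, and also $h^*dg/dy$, is a unit times a monomial in these equations. Outside a finite set of \emph{bad} primes, all of this extends to an integral model.

A \emph{weight} is a vector $w=(w_i)$ of non-negative reals such that the $Y_i$ with $w_i>0$ have a common point. Put
\[
 w(f)=\sum_iw_i\ord_{Y_i}(f\circ h),\qquad\chi(w)=\sum_iw_i\left(1+\ord_{Y_i}h^*dg\right).
\]
Define $\lambda(w)$ by letting $\lambda_1+\dots+\lambda_k$ be the least value of $w$ on a $k\times k$ minor. Call $w$ \emph{admissible} if $w(P)\ge w(\det)$ for all $P$. We claim that, for admissible $w$,
\begin{equation}\label{weight_inequality}
 m|\lambda(w)|-\chi(w)\le B(\lambda(w)).
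\end{equation}

The admissible weights form a finite union of rational polyhedral cones, so by homogeneity and continuity we may take $w$ integral. Let $p$ be large and split in $L$. Consider the points of $Y(\zed_p)$ at which the equation of each $Y_i$ has valuation $w_i$. By the Lang--Weil estimate and change of variables, their image under $h$ has measure $\gg p^{-\chi(w)}$. The image consists of bases of multiplicative lattices of type $\lambda(w)$, and the bases of one such lattice have measure at most $p^{-m|\lambda(w)|}$. So the left side of \eqref{weight_inequality} is at most $\dim\lambda(w)$. This proves the claim.

Now take any $p$ and $A$. Let $E/\bQ_p$ be a Galois extension of bounded degree containing $L$ and all $\sigma_j(A)$. Formula \eqref{def_g} defines a linear map from $(A/\bQ_p)^m\cong\bQ_p^{m^2}$ to matrices over $E$, which becomes an isomorphism after tensoring with $E$. Under it $|dg|/|\det g|^m$ pulls back to the usual Haar measure on $\GL_m(\bQ_p)$. This gives the set of bases of any lattice the measure $\prod_{i\le m}(1-p^{-i})>\frac14$. Thus
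\begin{equation}\label{count_as_integral}
 N_A'(\lambda)\le4p^{m|\lambda|}\int_U|dg|,
\end{equation}
where $U\subset\bQ_p^{m^2}$ is the set of bases of the rings being counted. Apart from a null set, each point of $U$ lifts uniquely to $Y(E)$.

Suppose that $p$ is not bad. By properness the lift is an integral point of one of the charts. The valuations $w_i=v(y_i)$ of the equations of the divisors form an admissible weight with bounded denominator. We have $\lambda(w)=\lambda$ and $|dg|=p^{-\chi(w)+\sum w_i}|dy|$. Let $U_w$ be the part of $U$ belonging to a given chart and weight, and set $w_i=0$ for the remaining coordinates. We show that
\begin{equation}\label{crofton}
 \int_{U_w}|dy|\ll p^{-\sum w_i}.
\end{equation}

Choose a basis $(\pi_l)$ of $E/\bQ_p$ such that $|\sum a_l\pi_l|=\max|a_l\pi_l|$ for all $a_l\in\bQ_p$, and write $y_i=\sum_ly_{il}\pi_l$. Multiplying by the conjugates of the denominator of $y_i$ shows that the $y_{il}$ are rational functions on $\bQ_p^{m^2}$ of bounded degree. On $U_w$ we have $|y_{il}|\le p^{-w_i}/|\pi_l|$ and
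\[
 |dy|\le\sum_{(l_i)}\Big(\prod_i|\pi_{l_i}|\Big)\Big|\bigwedge_idy_{il_i}\Big|.
\]
By B\'ezout's theorem, each fiber of the map $(y_{il_i})_i$ contains $O(1)$ points at which the Jacobian is non-zero. Change of variables now gives \eqref{crofton}.

Thus $\int_{U_w}|dg|\ll p^{-\chi(w)}$. By \eqref{weight_inequality}, only weights with $\chi(w)\ge m|\lambda|-B(\lambda)$ occur, and $O((1+T)^{m^2})$ of them have $\chi(w)\le T$. Summing over $w$ in \eqref{count_as_integral} proves the lemma for these $p$.

There are finitely many pairs $(p,A)$ with $p$ bad. For each, the points of $Y(E)$ above integral matrices form a compact set, which is a finite union of compact subsets of the charts. On these subsets the coordinates are bounded, and the units are bounded above and below. With $w_i=v(y_i)_+$, the identities between valuations used above therefore hold up to $O(1)$. A vector which satisfies a fixed finite system of homogeneous linear inequalities up to $O(1)$ is within $O(1)$ of an exact solution. So $w$ is within $O(1)$ of an admissible weight, and $\chi(w)\ge m|\lambda|-B(\lambda)-O(1)$. As $p$ is bounded, the same summation applies.
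\end{proof}

The second bound ignores the multiplication. It saves because, in a ramified algebra, many of the differences $\lambda_j-\lambda_i$ are not integers.

\begin{lemma}\label{ramified_lemma}
Uniformly in $p$, $A$ and $\lambda$, we have $N'_A(\lambda)\ll p^{\rho(\lambda)-m\fd/26}$.
\end{lemma}
\begin{proof}
If $\fd=0$ or $p\le n$, this follows from \eqref{birkhoff} and \eqref{compare_types}. So assume $\fd\ge1$ and $p>n$.

Give $A$ the norm $\|x\|=\max_j|\sigma_jx|$. Call a basis $(r_i)$ orthogonal if $\|\sum a_ir_i\|=\max\|a_ir_i\|$ for all $a_i\in\bQ_p$. For an orthogonal basis, both $\prod\|r_i\|/|\det(\sigma_jr_i)|$ and the multiset of the $\log_p\|r_i\|$ modulo $1$ are independent of the basis. Indeed, the determinant of a change of orthogonal basis is bounded by the ratio of the products of the norms, in both directions. The multiplicities are the lengths of the quotients of closed balls by open balls.

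Consider a factor of $A$ with ramification index $e$ and uniformizer $\pi$. It has the orthogonal basis $\zeta\pi^l$, where $0\le l<e$ and $\zeta$ runs over lifts of a basis of the residue field. As the ramification is tame, the first invariant is $1$. The second consists of the numbers $l/e$, each repeated according to the residue degree.

Let $A_0$ be the trace zero subspace. As $p\nmid n$, the sum $A=\bQ_p\oplus A_0$ is orthogonal, $R=\zed_p\oplus(R\cap A_0)$, and $\|x\|=\max_j|\sigma_jx-\sigma_0x|$ on $A_0$. Two norms have a common orthogonal basis \cite[Chapter II, \S1]{W67}, so $R\cap A_0$ has an orthogonal $\zed_p$-basis $r_1,\dots,r_m$. For this basis $|\det g|$ is the product of the norms of the rows of $g$. Hence, after reordering, $\|r_i\|=p^{-\lambda_i}$.

Let $\sA$ be the ring of endomorphisms of $A_0$ which do not increase norms. By the last paragraph, the lattices $R\cap A_0$ of geometric type $\lambda$ lie in one orbit of $\sA^\times$. In the basis $(r_i)$, the stabilizer of one of them is the unit group of $\sA\cap\mathrm{M}_m(\zed_p)$. The units have density at least $2^{-m^2}$ in this ring. Therefore
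\[
 N_A'(\lambda)\ll[\sA:\sA\cap\mathrm M_m(\zed_p)]=p^{\sum_{i<j}\lfloor\lambda_j-\lambda_i\rfloor}.
\]

Let $n_1$ be the total degree of the unramified factors of $A$, so that $n_1\le m-\fd$. The second invariant gives $\sum_je^{2\pi i\lambda_j}=n_1-1$. Since $x-\lfloor x\rfloor\ge\frac1\pi\sin^2\pi x$,
\[
 \rho(\lambda)-\sum_{i<j}\lfloor\lambda_j-\lambda_i\rfloor\ge\frac{m^2-(n_1-1)^2}{4\pi}\ge\frac{m\fd}{8\pi}\ge\frac{m\fd}{26}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{local_theorem}]
Combine Lemmas \ref{transfer_lemma} and \ref{ramified_lemma} with exponents $1-\theta$ and $\theta$. This gives
\[
 N_A'(\lambda)\ll(1+|\lambda|)^{m^2}p^{\gamma|\lambda|-\theta m(u(\lambda)+\fd/26)}.
\]
By \eqref{compare_types}, each $\mu$ corresponds to $O(1)$ geometric types $\lambda$, and $u(\mu)\le u(\lambda)+\fd$. The theorem follows with $\eta=\theta/52$.
\end{proof}

\section{Proof of Theorems \ref{main_theorem} and \ref{single_theorem}}
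Choose $n_0>m_0$ so that $\eta m\ge4(\log n)^2+10$ for $n\ge n_0$. By Theorem \ref{field_theorem},
\begin{equation}\label{field_sum}
 \sum_K|D_K|^{-\eta m/2}<\infty.
\end{equation}
Write $N_{K,p}(\mu)$ for $N_A(\mu)$ with $A=K\otimes\bQ_p$, and $\fd_p$ for the exponent of $p$ in $D_K$.

\begin{lemma}\label{product_lemma}
If $k=\prod p^{e_p}$ then
\[
 W_K(k,\phi)\ll\|\phi\|\prod_p\sum_{|\mu|=e_p}p^{u(\mu)+\fd_p/2}N_{K,p}(\mu)^{1-\delta_0}.
\]
\end{lemma}
\begin{proof}
The projection of $\sO_K$ to $1^\perp$ has covolume $\asymp|D_K|^{1/2}$. Its non-zero vectors have length $\gg1$, since $n$ times such a vector is an algebraic integer. A reduced basis therefore identifies $\sO_K/\zed$ with $\zed^m$, and $\Lambda_{\sO_K}$ with $\zed^mg$, where $\|g\|\|g^{-1}\|\ll|D_K|^{1/2}$.

Fix types $\mu_p$ with $|\mu_p|=e_p$. Let $S$ be the set of lattices $R/\zed$, where $R$ is an order of type $\mu_p$ at each $p$. Orders are specified independently at each prime, so $|S|=\prod_pN_{K,p}(\mu_p)$. By Lemma \ref{ring_lemma}, $S$ is stable under $\Gamma(q)$ for $q=\prod_pp^{u(\mu_p)}$. Apply Lemma \ref{mixing_lemma} to $\phi-\int\phi$, and sum over the types.
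\end{proof}

\begin{proof}[Proof of Theorem \ref{single_theorem}]
The factors in Lemma \ref{product_lemma} with $p\nmid kD_K$ equal $1$. Bounding the others by Theorem \ref{local_theorem} gives, for any $\epsilon>0$,
\begin{equation}\label{individual}
 W_K(k,\phi)\ll_\epsilon\|\phi\|\left(k^2|D_K|\right)^{(1-\delta_0)\frac\gamma2+\epsilon}|D_K|^{-\eta m/2}.
\end{equation}
Summing by means of \eqref{field_sum} proves \eqref{single_bound}.

Now suppose that each non-zero $e_p$ is at least $24m^5=6m/\delta_0$. By \eqref{birkhoff} and Lemmas \ref{ring_lemma} and \ref{free_lemma}, the number of orders of index $k$ is at least
\[
 \prod_{p\mid k}p^{\gamma(e_p-3m)}\ge k^{(1-\delta_0/2)\gamma}.
\]
Dividing \eqref{individual} by this proves the second assertion.
\end{proof}

Let $d$ attain the maximum defining $\alpha$. Let $\mu^0$ be the type with $m-d$ entries $1$ and $d$ entries $2$. Put $e_0=m+d$ and $\rho_0=d(m-d)$, so that $e_0\alpha=\rho_0+1$. The type $\mu^0$ is free, and $N_{K,p}(\mu^0)=p^{\rho_0}(1+O(1/p))$ is the number of $d$-dimensional subspaces of $\mathbb F_p^m$. By Lemma \ref{free_lemma} we may fix $\sigma<\alpha$ with
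\begin{equation}\label{def_sigma}
 \sigma>\gamma+\frac1{2m},\qquad\sigma>\max_{d'\ne d}\frac{d'(m-d')+1}{m+d'},\qquad e_0\sigma>(1-\delta_0)\rho_0+1.
\end{equation}
The last condition implies $e_0\sigma>\rho_0+\frac12$.

\begin{lemma}\label{euler_lemma}
There is $\delta_1>0$ such that, uniformly in $K$,
\begin{align}
 \sum_{\mu\ne0,\mu^0}p^{u(\mu)}N_{K,p}(\mu)p^{-\sigma|\mu|}&\ll p^{-1-\delta_1},&&p\nmid D_K,\label{unramified_sum}\\
 \sum_\mu p^{u(\mu)+\fd_p/2}N_{K,p}(\mu)p^{-\sigma(|\mu|+\fd_p/2)}&\ll p^{(\frac12-\eta m)\fd_p},&&p\mid D_K.\label{ramified_sum}
\end{align}
The types which are not free contribute $O(p^{-2})$ to \eqref{unramified_sum}. This last bound and \eqref{ramified_sum} hold for any fixed $\sigma>\gamma$.
\end{lemma}
\begin{proof}
The assertions for general $\sigma>\gamma$ follow at once from Theorem \ref{local_theorem}. A non-zero free type has $\mu_1\ge1$. If $\mu_1=1$ its entries are $1$ and $2$, and the second condition in \eqref{def_sigma} applies. If $\mu_1\ge2$ then $|\mu|\ge2m$. By Lemma \ref{free_lemma} these types contribute $O(p^{-2m(\sigma-\gamma)})$, and the first condition applies.
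\end{proof}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
By Lemma \ref{product_lemma}, the sum
\begin{equation}\label{twisted_series}
 \sum_k|W_K(k,\phi)|\left(k^2|D_K|\right)^{-\sigma/2}
\end{equation}
is at most $O(\|\phi\|)$ times an Euler product. At $p\nmid D_K$ the type $\mu^0$ contributes $O(p^{(1-\delta_0)\rho_0-e_0\sigma})$, which is summable over $p$ by \eqref{def_sigma}. The other non-zero types and the ramified primes are covered by Lemma \ref{euler_lemma}. So \eqref{twisted_series} is $O(\|\phi\||D_K|^{1-\eta m})$. By \eqref{field_sum}, its sum over $K$ is $O(\|\phi\|)$. Hence the left side of \eqref{absolute_sum} is $O(\|\phi\|X^{\sigma/2})$, as required.

It now suffices to prove \eqref{main_asymptotic} for $\phi=1$. Define $H(s)=\sum_{D\ge1}h(D)D^{-s/2}$ by
\[
 \sum_{K\in\Sigma}\sum_{R\subset\sO_K}|\Disc R|^{-s/2}=\zeta(e_0s-\rho_0)H(s).
\]
Then
\[
 H(s)=\sum_{K\in\Sigma}|D_K|^{-s/2}\prod_p\left(1-p^{\rho_0-e_0s}\right)\sum_\mu N_{K,p}(\mu)p^{-s|\mu|}.
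\]
The first factor at $p$ cancels the leading part of the term $\mu^0$, leaving terms of size $O(p^{2(\rho_0-e_0\sigma)}+p^{\rho_0-1-e_0\sigma})$ at $s=\sigma$. These are summable over $p$. By Lemma \ref{euler_lemma} and \eqref{field_sum}, $\sum|h(D)|D^{-\sigma/2}\ll1$. Moreover $H(\alpha)>0$, since each Euler product converges absolutely at $\alpha$ and has positive factors.

As $\rho_0\le e_0\sigma\le\rho_0+1$, for all $J>0$ we have
\[
 \sum_{j\le J}j^{\rho_0}=\frac{J^{e_0\alpha}}{\rho_0+1}+O(J^{e_0\sigma}).
\]
Take $J=(X/D)^{1/(2e_0)}$, multiply by $h(D)$ and sum over $D$. The number of orders with $|\Disc R|\le X$ in the fields of $\Sigma$ is therefore
\[
 \frac{H(\alpha)}{\rho_0+1}X^{\alpha/2}+O(X^{\sigma/2}).
\]
This proves \eqref{main_asymptotic}, with $c_\Sigma=H(\alpha)/(\rho_0+1)$.

Finally let $\phi$ be a cuspidal Hecke eigenform, and fix the type $\mu_p$ at every prime. If $\mu_p$ is free, then every lattice of this type is a ring. The sum over the choices at $p$ then multiplies $\phi$ by $N_{K,p}(\mu_p)$ and by an eigenvalue of $T_b$, where $b$ has type $\mu_p$. We have $\rho(\mu)\le m\sum_{i\le m/2}(\mu_{m+1-i}-\mu_i)$. So for $\mu_p\neq0$, Theorem \ref{hecke_theorem} and Lemma \ref{free_lemma} bound this factor by
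\[
 O\left(p^{(1-\frac1{3m})\rho(\mu_p)}\right)=O\left(p^{\gamma|\mu_p|-2}\right),
\]
where we used $|\mu_p|\ge m$ and $\gamma\ge6$. At the other primes we estimate trivially. By Lemma \ref{euler_lemma}, the sum \eqref{twisted_series} is then $O_{\phi,\sigma}(|D_K|^{1-\eta m})$ for every $\sigma>\gamma$. Summing over $K$ gives the bound $X^{\frac\gamma2+\epsilon}$.
\end{proof}

\end{document}
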